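\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}
\def\fs{{\mathfrak s}}

\def\amp{\operatorname{amp}}
\def\depth{\operatorname{depth}}
\def\Dfb{\operatorname{D}^{\operatorname{fg}}_{\operatorname{b}}}
\def\Ext{\operatorname{Ext}}
\def\fd{\operatorname{fd}}
\def\HH{\operatorname{H}}
\def\hh{\operatorname{h}}
\def\hgt{\operatorname{ht}}
\def\LTensor{\stackrel{\operatorname{L}}{\otimes}}
\def\pd{\operatorname{pd}}
\def\Supp{\operatorname{Supp}}
\def\Tor{\operatorname{Tor}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Notation}[Lemma]{Notation}

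\begin{document}

\setlength{\parskip}{6pt}

\title[Tensor powers and flatness]
{Tensor powers and flatness over regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A finitely generated module over a regular ring of dimension $d \geq 1$
is flat if its $d$th tensor power is torsion-free.  Vasconcelos
conjectured that this theorem of Auslander and Lichtenbaum extends to
algebras essentially of finite type.  The conjecture was known in
dimension at most two, and for base rings essentially smooth over a
field.

This paper proves it for every regular base ring, including the
ramified ones of mixed characteristic.

The main step is to show that the derived tensor product of two finitely
generated modules over a regular ring has amplitude zero as soon as it
has amplitude zero at the associated primes of the ordinary tensor
product.  This follows from a rigidity theorem: the local cohomology of
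the derived tensor product has no gaps in non-positive degrees.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec:introduction}

Over a Dedekind domain, a module is flat precisely when it is
torsion-free.  This fails in higher dimension, but Auslander discovered
that it can be repaired by passing to a tensor power.  If $R$ is an
unramified regular local ring of dimension $d \geq 1$ and $M$ is a
finitely generated $R$-module, then $M$ is free if
$M^{\otimes d} = M \otimes_R \cdots \otimes_R M$ is torsion-free, see
\cite{Auslander}.  Lichtenbaum's rigidity theorem \cite{Lichtenbaum}
extended this to all regular local rings.

In geometry, the modules whose flatness matters are usually finitely
generated only over an $R$-algebra.  Vasconcelos conjectured in
\cite{Vasconcelos} that Auslander's criterion holds for algebras
essentially of finite type over a regular ring, and proved this in
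dimension two.  Geometrically, the conjecture says that a failure of
flatness over a regular base always produces an irreducible or embedded
component of a fibre power which does not dominate the base.

For smooth complex base varieties, the conjecture was proved by Galligo
and Kwieci\'nski \cite{GK} under an equidimensionality assumption, and
by Adamus, Bierstone, and Milman \cite{ABM} in general.  Avramov and
Iyengar \cite{AI} proved it when $R$ is essentially smooth over an
arbitrary field.  To our knowledge this is the best result to date.  It
does not cover rings of mixed characteristic.

The present paper proves the conjecture in full.

\medskip
\noindent
{\em First main Theorem. }
All rings are commutative and noetherian.  Vasconcelos's conjecture is
the case $M = A$ of the following.

\noindent
{\bf Theorem A. }
{\em
Let $R$ be a regular ring, $A$ an $R$-algebra essentially of finite
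type, and $M$ a finitely generated $A$-module.  Suppose that
$M^{\otimes n}$ is torsion-free over $R$ for some positive integer
$n \geq \dim R$.  Then $M$ is flat over $R$.
}

This is a consequence of an inequality which allows different factors,
needs torsion-freeness at a single point only, and permits $R$ to have
hypersurface singularities.  A ring will be called {\em admissible} if
its completed local rings are hypersurfaces in unramified regular local
rings, see Setup \ref{set:blanket}.  Every regular ring is admissible.
Flat dimension is denoted by $\fd$.

\noindent
{\bf Theorem A${}^{\prime}$. }
{\em
Let $R$ be an admissible ring.  For $1 \leq i \leq n$, let $A_i$ be an
$R$-algebra essentially of finite type and $M_i$ a finitely generated
$A_i$-module.  Let $\fq$ be a prime ideal of
$A_1 \otimes_R \cdots \otimes_R A_n$, with contractions $\fq_i$ to $A_i$
and $\fr$ to $R$.

Suppose that $\fd_R (M_i)_{\fq_i} < \infty$ for each $i$, and that
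$(M_1 \otimes_R \cdots \otimes_R M_n)_{\fq}$ is non-zero and
torsion-free over $R$.  Then
\[
  \amp \bigl( M_1 \LTensor_R \cdots \LTensor_R M_n \bigr)_{\fq} = 0
\]
and
\[
  \sum_{i=1}^n \fd_R (M_i)_{\fq_i}
  \leq \max \{\, 0 \,,\, \dim R_{\fr} - 1 \,\}.
\]
}

\noindent
Here $\amp$ is the amplitude, that is, the distance between the highest
and the lowest non-zero homology module.  The assumption on flat
dimensions is automatic when $R$ is regular.

\medskip
\noindent
{\em Second main Theorem. }
The substance of Theorem A${}^{\prime}$ is the statement about
amplitude.  For finitely generated $R$-modules, Auslander obtains it by
embedding a torsion-free module in a free one and applying rigidity of
$\Tor$ to the cokernel.  No such embedding exists for an affine chart of
a blow-up.  We replace this step by a rigidity theorem for local
cohomology.

\noindent
{\bf Theorem B. }
{\em
Let $(R,\fm)$ be an admissible local ring.  Let $M$ and $N$ be non-zero
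finitely generated $R$-modules with $\Tor^R_j(M,N) = 0$ for $j \gg 0$.
Then
\[
  \HH^j_{\fm} \bigl( M \LTensor_R N \bigr) \not= 0
  \;\;\mbox{ whenever }\;\;
  \depth \bigl( M \LTensor_R N \bigr) \leq j \leq 0.
\]
}

\noindent
If $R$ is regular, then the assumption on $\Tor$ always holds, and the
lower end of the interval is $\depth M + \depth N - \dim R$.
Localization turns Theorem B into the following.

\noindent
{\bf Theorem B${}^{\prime}$. }
{\em
Let $R$, $M$, and $N$ be as in Theorem B, and let $i \geq 0$.  Each
minimal element of
\[
  \bigcup_{j > i} \Supp \Tor^R_j(M,N)
\]
is an associated prime of $\Tor^R_i(M,N)$.
}

\noindent
When $\Tor_i^R(M,N) = 0$, this is Lichtenbaum's rigidity theorem.  When
$i = 0$, it says that $M \LTensor_R N$ has amplitude zero if it has
amplitude zero at each associated prime of $M \otimes_R N$.

\medskip
\noindent
{\em Comments and connections. }
The argument shares two devices with J\o rgensen's proof of the amplitude
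inequality for Differential Graded (DG) modules,
\cite[thm.\ 4.1]{Jorgensen}, which builds on Iversen's paper
\cite{Iversen}.  There, the amplitude of a derived tensor product is
controlled by its depth, which an Auslander-Buchsbaum formula computes.
The comparison is made at a prime which is minimal in a union of
supports of homology modules.  Moreover, a DG module $L$ over a DG
algebra $\Lambda$ is studied through
$\HH_0(\Lambda) \LTensor_{\Lambda} L$.

The first two devices are used here in Lemma \ref{lem:E_positive} and in
the proofs of Theorems B${}^{\prime}$ and A${}^{\prime}$.  The third
has an analogue in Section \ref{sec:rigidity}.  For $R = Q/(g)$, the DG algebra
$\Lambda = R \LTensor_Q R$ has amplitude one, and $L = M \LTensor_Q N$
satisfies $\HH_0(\Lambda) \LTensor_{\Lambda} L \cong M \LTensor_R N$.
However, we need an upper bound on amplitude, while \cite{Jorgensen}
gives a lower bound.  The New Intersection Theorem is the
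numerical input there; here it is an inequality for partial Euler
characteristics.

Partial Euler characteristics and reduction to the diagonal are due to
Serre \cite{Serre}.  Positivity of the partial Euler characteristics of
$\Tor$ over unramified regular local rings is due to Lichtenbaum
\cite{Lichtenbaum} and Hochster \cite{Hochster}.  For those rings,
Theorem B${}^{\prime}$ could also be deduced from their work.  For
ramified rings, such positivity is a conjecture of Serre which, as far
as we know, remains open.

The new point of this paper is to form the partial Euler characteristics
from {\em local cohomology} instead of homology.  They are still
positive in the unramified case, and Lichtenbaum's length count for a
hypersurface, when applied to them, reaches the ramified case.  The last
step, from vanishing of $\Tor$ to flatness, follows Auslander and the
adaptations of his argument in \cite{ABM}, \cite{AI}, and \cite{GK}.

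The closest precursor of Theorem B is the work of Huneke and Wiegand
\cite{HW} on local cohomology of tensor products over hypersurfaces.  It
imposes Serre conditions, which the modules arising in Theorem A need
not satisfy.  For recent amplitude inequalities for local cohomology,
see \cite{CFH}.

The exponent in Theorem A is optimal, as a standard example shows.  Let
$R$ be regular local with regular parameters $x_1, \ldots, x_d$ where
$d \geq 2$, and set
\[
  A = R[t_1, \ldots, t_d]/(x_1t_1 + \cdots + x_dt_d).
\]
This is not flat, since $\Tor_1^R(R/\fm,A) \not= 0$.  The ring
$A^{\otimes (d-1)}$ is defined by $d-1$ equations in a polynomial ring.
Off the closed fibre it is smooth over $R$ of codimension $d-1$, while
the closed fibre has codimension $d$.  Hence it is a complete
intersection with no associated prime in the closed fibre, and so it is
torsion-free.

The assumption on flat dimensions in Theorem A${}^{\prime}$ cannot be
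dropped.  Over $R = k[x,y]/(xy)$, the module $R/(x)$ is torsion-free, is
isomorphic to all its tensor powers, and is not flat.

Section \ref{sec:background} fixes notation and lists the results quoted
from the literature.  Sections \ref{sec:estimates} and
\ref{sec:diagonal} establish the inequalities for partial Euler
characteristics.  Theorems B and B${}^{\prime}$ are proved in Section
\ref{sec:rigidity}, and Theorems A and A${}^{\prime}$ in Section
\ref{sec:flatness}.

\section{Background}
\label{sec:background}

This Section collects the conventions and standard facts on which the
proofs rest.

\begin{Setup}
\label{set:blanket}
A regular local ring is {\em unramified} if it contains a field, or if
its residue characteristic $p > 0$ lies outside the square of the
maximal ideal.

A ring $R$ is {\em admissible} if, for each prime ideal $\fr$, the
completion of $R_{\fr}$ has the form $Q/(g)$, where $Q$ is a complete
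unramified regular local ring and $g \not= 0$.

An $R$-module is {\em torsion-free} if each non-zero-divisor of $R$ acts
injectively on it.
\hfill $\Box$
\end{Setup}

\begin{Remark}
\label{rmk:admissible}
By Cohen's structure theorems, \cite[\S 29]{Matsumura}, the ring $Q$ in
Setup \ref{set:blanket} is a power series ring over a complete discrete
valuation ring $V$.  If $Q$ contains a field, then $V$ is the power
series ring in one of the variables.

Regular rings are admissible.  Indeed, let $R$ be complete regular local
of dimension $d$.  If $R$ contains a field, then $R = R[[t]]/(t)$ will
do.  Otherwise, $R$ is a quotient of $V[[x_1, \ldots, x_d]]$ for a Cohen
ring $V$, and the kernel is a prime of height one, hence principal.

If $R$ is admissible, then so is each localization of a polynomial ring
$R[t_1, \ldots, t_s]$.  Namely, each of its completed local rings has
the form $Q^{\prime}/(g)$, where $Q^{\prime}$ is the completion of
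$Q[t_1, \ldots, t_s]$ at a prime over the maximal ideal of $Q$.  The
ring $Q^{\prime}$ is regular.  It is unramified because either it
contains a field or $Q^{\prime}/(p)$ is regular.

Finally, an admissible ring $R$ is Cohen-Macaulay.  So a finitely
generated module over a noetherian $R$-algebra is torsion-free over $R$
if and only if all its associated primes contract to minimal primes of
$R$.
\hfill $\Box$
\end{Remark}

\begin{Notation}
\label{not:blanket}
Complexes are graded homologically, $\Sigma$ is suspension, and $\ell$
is length.  For a complex $X$, the numbers $\sup X$ and $\inf X$ are the
supremum and the infimum of $\{\, i \mid \HH_i(X) \not= 0 \,\}$, and
$\amp X = \sup X - \inf X$.  The derived category of complexes over a
ring $S$ with finitely generated total homology is $\Dfb(S)$.  The
submodule of $M$ consisting of elements killed by a power of an ideal
$\fa$ is $\Gamma_{\fa}(M)$.

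Local cohomology will also be graded homologically.  For a prime ideal
$\fp$ of $S$, set
\[
  \hh_i^{\fp}(X) = \HH^{-i}_{\fp S_{\fp}}(X_{\fp}),
  \;\;\;\;\;
  \depth X_{\fp} = - \sup \{\, i \mid \hh_i^{\fp}(X) \not= 0 \,\}.
\]
This agrees with the other usual definitions of depth by
\cite[thm.\ 2.1]{FI}.  The modules $\hh_i^{\fp}(X)$ and their lengths
are unaffected by completing $S_{\fp}$, and by restricting scalars along
a surjection onto $S$.  They vanish for $i > \sup X$, so
\begin{equation}
\label{equ:depth_sup}
  \depth X_{\fp} \geq - \sup X.
\end{equation}

Let $X$ be in $\Dfb(S)$.  If $\hh_i^{\fp}(X)$ has finite length over
$S_{\fp}$ for each $i \geq a$, then we say that the partial Euler
characteristic
\[
  \chi_a^{\fp}(X)
  = \sum_{i \geq a} (-1)^{i-a} \, \ell \bigl( \hh_i^{\fp}(X) \bigr)
\]
is {\em defined}.
\hfill $\Box$
\end{Notation}

\begin{Remark}
\label{rmk:quoted}
The following four results will be used.

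(a) {\em The depth formula}, \cite[thm.\ 2.4]{FI}; compare
\cite[lem.\ 2.3]{Jorgensen}.  Let $S$ be local with residue field $k$,
let $P$ be an $S$-module of finite flat dimension with
$k \LTensor_S P \not\cong 0$, and let $X$ be in $\Dfb(S)$.  Then
\[
  \depth \bigl( P \LTensor_S X \bigr)
  = \depth X - \sup \bigl( k \LTensor_S P \bigr).
\]
If $P$ is finitely generated, then the supremum is $\pd_S P$.

(b) {\em Local duality}, \cite[thm.\ V.6.2]{Hartshorne}.  Let $S$ be
regular and let $X$ be in $\Dfb(S)$.  Then $\hh_i^{\fp}(X)$ is the
Matlis dual of the finitely generated $S_{\fp}$-module
\[
  W_i^{\fp}(X) = \Ext_S^{\hgt \fp + i}(X,S)_{\fp}.
\]
In particular, the two modules have the same length, finite or not.  If
$\fq \subseteq \fp$ and $c = \hgt \fp - \hgt \fq$, then the definition
gives
\begin{equation}
\label{equ:shift}
  W_i^{\fp}(X)_{\fq} \cong W_{i+c}^{\fq}(X).
\end{equation}

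(c) {\em The associativity formula}, \cite[lem.\ A.2.7]{Fulton}.  Let
$S$ be local, $x$ an element of its maximal ideal, and $W$ a finitely
generated module with $\ell(W/xW) < \infty$.  Then $\dim W \leq 1$ and
\[
  \ell(W/xW) - \ell(0 :_W x)
  = \sum_{\fq} \ell \bigl( S/(\fq + xS) \bigr) \, \ell(W_{\fq}),
\]
where $\fq$ runs through the primes with $\dim S/\fq = 1$ and
$x \not\in \fq$.  All these lengths are finite, and almost all terms are
zero.

(d) {\em The local criterion for flatness}.  Let $R \rightarrow S$ be a
flat local homomorphism, $k$ the residue field of $R$, and $L \not= 0$ a
finitely generated $S$-module.  Then
\[
  \fd_R L = \sup \bigl( k \LTensor_R L \bigr).
\]
This is \cite[thm.\ 22.3]{Matsumura} applied to the syzygies of $L$ over
$S$.
\hfill $\Box$
\end{Remark}

\begin{Remark}
\label{rmk:triangle}
Let $g$ be a non-zero-divisor in a ring $Q$, set $R = Q/(g)$, and let
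$M$ and $N$ be $R$-modules.  The complex of $R$-modules $R \LTensor_Q N$
has homology $N$ in degrees $0$ and $1$ and no other homology.
Truncating it and applying $M \LTensor_R -$ gives the distinguished
triangle
\begin{equation}
\label{equ:triangle}
  \Sigma \bigl( M \LTensor_R N \bigr)
  \rightarrow M \LTensor_Q N
  \rightarrow M \LTensor_R N
  \rightarrow \Sigma^2 \bigl( M \LTensor_R N \bigr).
\end{equation}
\hfill $\Box$
\end{Remark}

\section{Euler characteristic estimates}
\label{sec:estimates}

This Section introduces a positivity condition on complexes and shows
that it survives tensoring with a Koszul complex.  The first Lemma
relates local cohomology to homology.

\begin{Lemma}
\label{lem:finite_length}
Let $X$ be in $\Dfb(S)$, and suppose that $\HH_j(X)_{\fp}$ has finite
length for each $j > a$.  Then
\[
  \hh_j^{\fp}(X) \cong \HH_j(X)_{\fp} \;\mbox{ for } j > a,
  \;\;\;\;\;
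  \hh_a^{\fp}(X) \cong \Gamma_{\fp} \bigl( \HH_a(X)_{\fp} \bigr).
\]
\end{Lemma}

\begin{proof}
Consider the spectral sequence
\[
  \HH^s_{\fp S_{\fp}} \bigl( \HH_j(X)_{\fp} \bigr)
  \Rightarrow \hh_{j-s}^{\fp}(X).
\]
The terms with $s > 0$ and $j > a$ vanish.  Hence only terms with
$s = 0$ contribute in total degrees $\geq a$.  No differential hits
these terms.  A differential leaving position $(0,j)$ with $j \geq a$
lands in position $(r,j+r-1)$ for some $r \geq 2$, where the term is
zero.
\end{proof}

\begin{Definition}
\label{def:positive}
A complex $X$ in $\Dfb(S)$ is {\em positive} if the following hold for
each prime $\fp$ and each $a \geq 0$ such that $\chi_a^{\fp}(X)$ is
defined.
\begin{itemize}
  \item[(P1)]  $\chi_a^{\fp}(X) \geq 0$.

\smallskip
  \item[(P2)]  If $a \geq 1$ and $\chi_a^{\fp}(X) = 0$, then
  $\hh_i^{\fp}(X) = 0$ for each $i \geq a$.
\end{itemize}
\end{Definition}

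\begin{Proposition}
\label{pro:cone}
Let $S$ be a regular ring, let $X$ in $\Dfb(S)$ be positive, and let $x$
be in $S$.  Then the mapping cone $Y$ of $x : X \rightarrow X$ is
positive.
\end{Proposition}

\begin{proof}
Fix $\fp$ and $a \geq 0$ such that $\chi_a^{\fp}(Y)$ is defined.  If $x$
is not in $\fp$ then $Y_{\fp} \cong 0$, so assume $x \in \fp$.  Write
$W_i = W_i^{\fp}(X)$.  The long exact sequence of $\Ext$ modules breaks
into short exact sequences
\begin{equation}
\label{equ:ses}
  0 \rightarrow W_{i-1}/xW_{i-1}
  \rightarrow W_i^{\fp}(Y)
  \rightarrow (0 :_{W_i} x) \rightarrow 0.
\end{equation}
The middle term has finite length for $i \geq a$.  So $W_j/xW_j$ has
finite length for $j \geq a-1$, and Remark \ref{rmk:quoted}(c) applies
to these $W_j$.

Let $\Phi$ be the set of primes $\fq \subseteq \fp$ with
$\hgt \fq = \hgt \fp - 1$ and $x \not\in \fq$.  For $j \geq a-1$, the
support of $W_j$ is contained in $\Phi \cup \{ \fp \}$.  For $\fq$ in
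$\Phi$, set
\[
  m_{\fq} = \ell \bigl( S_{\fp}/(\fq + xS)S_{\fp} \bigr) > 0.
\]
Equation \eqref{equ:shift} gives $(W_j)_{\fq} \cong W_{j+1}^{\fq}(X)$.
Hence $\chi_a^{\fq}(X)$ is defined, and
\[
  \chi_a^{\fq}(X)
  = \sum_{j \geq a-1} (-1)^{j-a+1} \, \ell \bigl( (W_j)_{\fq} \bigr).
\]
Taking the alternating sum of lengths in \eqref{equ:ses} over
$i \geq a$ yields
\begin{align*}
  \chi_a^{\fp}(Y)
  = {} & \ell(0 :_{W_{a-1}} x) \\
    & + \sum_{j \geq a-1} (-1)^{j-a+1}
      \bigl( \ell(W_j/xW_j) - \ell(0 :_{W_j} x) \bigr),
\end{align*}
and by Remark \ref{rmk:quoted}(c) this reads
\begin{equation}
\label{equ:key}
  \chi_a^{\fp}(Y)
  = \ell(0 :_{W_{a-1}} x)
    + \sum_{\fq \in \Phi} m_{\fq} \, \chi_a^{\fq}(X).
\end{equation}
Each term on the right is non-negative, so (P1) holds for $Y$.

Now suppose $a \geq 1$ and $\chi_a^{\fp}(Y) = 0$.  Then each term on the
right of \eqref{equ:key} is zero.  Condition (P2) for $X$ gives
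$(W_j)_{\fq} = 0$ for each $\fq$ in $\Phi$ and each $j \geq a-1$.  So
$W_j$ has finite length for $j \geq a-1$.  The element $x$ acts both
nilpotently and injectively on $W_{a-1}$, whence $W_{a-1} = 0$.

It follows that $\chi_{a-1}^{\fp}(X)$ and $\chi_a^{\fp}(X)$ are defined
and that
\[
  \chi_{a-1}^{\fp}(X) + \chi_a^{\fp}(X) = \ell(W_{a-1}) = 0.
\]
Since $a - 1 \geq 0$, both summands are non-negative by (P1).  So
$\chi_a^{\fp}(X) = 0$, and (P2) gives $W_j = 0$ for $j \geq a$.  The
sequences \eqref{equ:ses} now show $W_i^{\fp}(Y) = 0$ for $i \geq a$,
which is (P2) for $Y$.
\end{proof}

\section{Reduction to the diagonal}
\label{sec:diagonal}

This Section shows that derived tensor products over a power series ring
are positive.

Let $V$ be a complete discrete valuation ring with uniformizer $\pi$ and
residue field $k$.  Set
\[
  Q = V[[x_1, \ldots, x_m]], \;\;\;\;\;
  S = V[[x_1, \ldots, x_m, y_1, \ldots, y_m]].
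\]
There are flat local $V$-algebra homomorphisms
$\alpha, \beta : Q \rightarrow S$ with $\alpha(x_i) = x_i$ and
$\beta(x_i) = y_i$.  For finitely generated $Q$-modules $M$ and $N$, let
$M^{\alpha}$ and $N^{\beta}$ be the base changes to $S$ along $\alpha$
and $\beta$, and set
\[
  E(M,N) = M^{\alpha} \LTensor_S N^{\beta}.
\]
A short exact sequence in either variable gives a distinguished
triangle.

The next Lemma belongs to Serre's theory of completed $\Tor$, see
\cite[chp.\ V]{Serre}.  We include the short proof.

\begin{Lemma}
\label{lem:E}
The complex $E = E(M,N)$ has the following properties.
\begin{itemize}
  \item[(i)]  $\HH_i(E) = 0$ for $i \geq 2$.

\smallskip
  \item[(ii)]  $\HH_1(E)$ is killed by a power of $\pi$.

\smallskip
  \item[(iii)]  If $\pi$ kills $M$ and $N$, then
  $\HH_1(E) \cong \HH_0(E)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Since $\beta$ is flat, $\HH_i(E) \cong \Tor_i^Q(M^{\alpha},N)$, where
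$Q$ acts on $M^{\alpha}$ through $\beta$.  The sequence
$y_1, \ldots, y_m$ is regular on $M^{\alpha} = M[[y_1, \ldots, y_m]]$
with quotient $M$.

Suppose that $\pi$ acts injectively on $M$.  Then
$y_1, \ldots, y_m, \pi$ is regular on $M^{\alpha}$.  This sequence is
the image under $\beta$ of a regular system of parameters of $Q$.  So
$M^{\alpha}$ is flat through $\beta$ by Remark \ref{rmk:quoted}(d), and
$\HH_i(E) = 0$ for $i \geq 1$.  For general $M$, applying this to a
first syzygy of $M$ gives (i), and applying it to $M/\Gamma_{(\pi)}(M)$
gives (ii).

If $\pi$ kills $M$ and $N$, then the same argument shows that
$M^{\alpha}$ is flat over $k[[y_1, \ldots, y_m]]$.  So
$M^{\alpha} \LTensor_{S/(\pi)} N^{\beta}$ has homology only in degree
zero.  The triangle \eqref{equ:triangle} for $S \rightarrow S/(\pi)$ now
gives (iii).
\end{proof}

\begin{Lemma}
\label{lem:E_positive}
The complex $E = E(M,N)$ is positive over $S$.
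\end{Lemma}

\begin{proof}
Let $\fp$ be a prime of $S$.  Lemmas \ref{lem:finite_length} and
\ref{lem:E}(i) give $\hh_i^{\fp}(E) = 0$ for $i \geq 2$ and
\begin{equation}
\label{equ:h1}
  \hh_1^{\fp}(E) \cong \Gamma_{\fp} \bigl( \HH_1(E)_{\fp} \bigr).
\end{equation}
So (P1) and (P2) are clear for $a \geq 1$, and it remains to prove
\begin{equation}
\label{equ:goal}
  \ell \bigl( \hh_1^{\fp}(E) \bigr)
  \leq \ell \bigl( \hh_0^{\fp}(E) \bigr).
\end{equation}
We may assume $\hh_1^{\fp}(E) \not= 0$.  Then $\depth E_{\fp} = -1$, and
$\pi$ is in $\fp$ by Lemma \ref{lem:E}(ii).  Set
\[
  \fa = \alpha^{-1}(\fp), \;\;\;\;\;
  \fb = \beta^{-1}(\fp), \;\;\;\;\;
  J = \alpha(\fa)S + \beta(\fb)S.
\]
Note that $M_{\fa}$ and $N_{\fb}$ are non-zero.

First we show that $\fp$ is minimal over $J$.  A prime $\fq$ with
$J \subseteq \fq \subseteq \fp$ also contracts to $\fa$ and $\fb$.  Flat
local base change preserves projective dimension, so the depth formula
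gives
\[
  \depth E_{\fq}
  = \hgt \fq - \pd_{Q_{\fa}} M_{\fa} - \pd_{Q_{\fb}} N_{\fb}.
\]
Comparing with the case $\fq = \fp$ shows
$\depth E_{\fq} = \hgt \fq - \hgt \fp - 1$.  But
$\depth E_{\fq} \geq -1$ by \eqref{equ:depth_sup}, so $\fq = \fp$.

Next we shrink the modules.  Set $M_0 = \Gamma_{\fa}(M)$ and
$\overline{M} = M/M_0$.  By prime avoidance, some $f$ in $\fa$ acts
injectively on $\overline{M}$.  Since
$\HH_2(E(\overline{M}/f\overline{M},N)) = 0$, the element $\alpha(f)$ of
$\fp$ acts injectively on $\HH_1(E(\overline{M},N))$.  Hence
$\hh_i^{\fp}(E(\overline{M},N)) = 0$ for $i \geq 1$, by Equation
\eqref{equ:h1} for $\overline{M}$ and $N$.  It follows that
\[
  \hh_i^{\fp}(E(M_0,N)) \rightarrow \hh_i^{\fp}(E(M,N))
\]
is bijective for $i = 1$ and injective for $i = 0$.  The same argument
applies to $N_0 = \Gamma_{\fb}(N)$ in the second variable.  So it is
enough to prove \eqref{equ:goal} when $M$ is killed by a power of $\fa$
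and $N$ by a power of $\fb$.

For such modules, the homology of $E(M,N)_{\fp}$ is killed by a power of
$J$, so has finite length.  By Lemma \ref{lem:finite_length}, the
difference between the two sides of \eqref{equ:goal} is the Euler
characteristic
\[
  \ell \bigl( \HH_0(E(M,N))_{\fp} \bigr)
  - \ell \bigl( \HH_1(E(M,N))_{\fp} \bigr),
\]
which is additive in $M$ and in $N$.  As $\pi$ is in both $\fa$ and
$\fb$, the modules have finite filtrations with quotients killed by
$\pi$.  So the Euler characteristic is zero by Lemma \ref{lem:E}(iii).
\end{proof}

\begin{Proposition}
\label{pro:Q_positive}
If $M$ and $N$ are finitely generated $Q$-modules, then
$M \LTensor_Q N$ is positive over $Q$.
\end{Proposition}

\begin{proof}
Consider the surjection $S \rightarrow Q$ which sends both $x_i$ and
$y_i$ to $x_i$.  It is left inverse to $\alpha$ and to $\beta$, so
\[
  M \LTensor_Q N \cong Q \LTensor_S E(M,N).
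\]
The $S$-module $Q$ is resolved by the Koszul complex on
$x_1 - y_1, \ldots, x_m - y_m$.  Hence, as a complex over $S$, the right
hand side arises from $E(M,N)$ by taking $m$ successive mapping cones of
multiplication maps.  It is positive over $S$ by Lemma
\ref{lem:E_positive} and Proposition \ref{pro:cone}.  Restriction along
$S \rightarrow Q$ does not change local cohomology, so it is also
positive over $Q$.
\end{proof}

\section{Local cohomology of derived tensor products}
\label{sec:rigidity}

This Section passes from $Q$ to a hypersurface in $Q$, and deduces
Theorems B and B${}^{\prime}$.  The length count in the next proof is
modelled on the one for $\Tor$ in \cite{Lichtenbaum}.

\begin{Theorem}
\label{thm:rigid}
Let $Q$ be as in Section \ref{sec:diagonal}, and set $R = Q/(g)$ where
$g \not= 0$.  Let $M$ and $N$ be finitely generated $R$-modules such
that $X = M \LTensor_R N$ has bounded homology.  Let $\fp$ be a prime of
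$Q$ and let $a \geq 0$.  Then
\[
  \hh_a^{\fp}(X) = 0
  \;\; \Rightarrow \;\;
  \hh_i^{\fp}(X) = 0 \mbox{ for each } i \geq a.
\]
\end{Theorem}

\begin{proof}
View $X$ as an object of $\Dfb(Q)$.  We use induction on $\hgt \fp$, for
all $a \geq 0$ at once.

Suppose $\hh_a^{\fp}(X) = 0$.  Let $\fq \subsetneq \fp$ be a prime and
set $c = \hgt \fp - \hgt \fq$.  Equation \eqref{equ:shift} gives
$\hh_{a+c}^{\fq}(X) = 0$.  By induction, $\hh_{i+c}^{\fq}(X) = 0$ for
$i \geq a$, that is, $W_i^{\fp}(X)_{\fq} = 0$ for $i \geq a$.  This
holds for each such $\fq$, so $\hh_i^{\fp}(X)$ has finite length for
$i \geq a$.  If $\hgt \fp = 0$, then the same conclusion is immediate.

Set $Y = M \LTensor_Q N$.  The triangle \eqref{equ:triangle} gives exact
sequences
\[
  \hh_{i+1}^{\fp}(X)
  \stackrel{\xi_{i+1}}{\longrightarrow} \hh_{i-1}^{\fp}(X)
  \longrightarrow \hh_i^{\fp}(Y)
  \longrightarrow \hh_i^{\fp}(X)
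  \stackrel{\xi_i}{\longrightarrow} \hh_{i-2}^{\fp}(X).
\]
For $i \geq a$, let $s_i$ be the length of $\hh_i^{\fp}(X)$ and let
$r_i$ be the length of the image of $\xi_i$.  These numbers are finite,
and they vanish for $i \gg 0$ because $X$ has bounded homology.  For
$i \geq a+1$,
\[
  \ell \bigl( \hh_i^{\fp}(Y) \bigr) = (s_{i-1} - r_i) + (s_i - r_{i+1}).
\]
So $\chi_{a+1}^{\fp}(Y)$ is defined, and the alternating sum telescopes
to
\[
  \chi_{a+1}^{\fp}(Y) = s_a - r_{a+1} = - r_{a+1} \leq 0.
\]

By Proposition \ref{pro:Q_positive}, the complex $Y$ is positive.  Hence
$\chi_{a+1}^{\fp}(Y) = 0$ by (P1), and $\hh_i^{\fp}(Y) = 0$ for
$i \geq a+1$ by (P2).  Consequently
\[
  \xi_{i+2} : \hh_{i+2}^{\fp}(X) \rightarrow \hh_i^{\fp}(X)
\]
is surjective for each $i \geq a$.  Since $\hh_i^{\fp}(X)$ vanishes for
$i \gg 0$, it vanishes for each $i \geq a$.
\end{proof}

{
\noindent
{\it Proof } (of Theorems B and B${}^{\prime}$).
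Set $X = M \LTensor_R N$.  For Theorem B we may complete $R$, and then
$R = Q/(g)$ as in Theorem \ref{thm:rigid} by Remark
\ref{rmk:admissible}.  If $\HH_{\fm}^j(X) = 0$ for some $j \leq 0$, then
Theorem \ref{thm:rigid} with $a = -j$ gives $\depth X > j$.  This proves
Theorem B.

For Theorem B${}^{\prime}$, let $\fp$ be minimal in
$\bigcup_{j > i} \Supp \HH_j(X)$.  The modules $\HH_j(X)_{\fp}$ with
$j > i$ have finite length and are not all zero.  So Lemma
\ref{lem:finite_length} gives
\[
  \depth X_{\fp} = - \sup X_{\fp} < -i \leq 0.
\]
Theorem B, applied over the admissible local ring $R_{\fp}$, shows
$\hh_i^{\fp}(X) \not= 0$.  By Lemma \ref{lem:finite_length} this module
is $\Gamma_{\fp}(\HH_i(X)_{\fp})$, so $\fp$ is associated to $\HH_i(X)$.
\hfill $\Box$
\medskip
}

\section{Flatness and torsion-free tensor products}
\label{sec:flatness}

This Section derives Theorems A and A${}^{\prime}$ from Theorem
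B${}^{\prime}$.

\begin{Lemma}
\label{lem:support}
For $1 \leq i \leq n$, let $A_i$ be an $R$-algebra essentially of finite
type and $L_i$ a finitely generated $A_i$-module.  Let $\fq$ be a prime
of $A_1 \otimes_R \cdots \otimes_R A_n$ with contractions $\fq_i$.  Then
\[
  (L_1 \otimes_R \cdots \otimes_R L_n)_{\fq} \not= 0
  \; \Leftrightarrow \;
  (L_i)_{\fq_i} \not= 0 \mbox{ for each } i.
\]
\end{Lemma}

\begin{proof}
Let $\kappa$ be the residue field at $\fq$.  The fibre of
$L_1 \otimes_R \cdots \otimes_R L_n$ at $\fq$ is the tensor product over
$\kappa$ of the vector spaces $L_i \otimes_{A_i} \kappa$.  Now use
Nakayama's Lemma.
\end{proof}

\begin{Proposition}
\label{pro:two}
Let $R$ be admissible, and let $A$ and $B$ be localizations of
polynomial rings over $R$.  Let $M$ and $N$ be finitely generated
modules over $A$ and $B$, respectively.  Let $\fq$ be a prime of
$A \otimes_R B$ with contractions $\fa$ to $A$ and $\fb$ to $B$.

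Suppose that $M_{\fa}$ is non-zero of finite flat dimension over $R$,
and that $(M \otimes_R N)_{\fq}$ is torsion-free over $R$.  Then
\begin{itemize}
  \item[(i)]  $\Tor_j^R(M,N)_{\fq} = 0$ for $j \geq 1$.

\smallskip
  \item[(ii)]  $N_{\fb}$ is torsion-free over $R$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i).  The local ring $C = (A \otimes_R B)_{\fq}$ is admissible by Remark
\ref{rmk:admissible}, and it is flat over $A$ and over $B$.  Let $F$ and
$G$ be free resolutions of $M$ over $A$ and of $N$ over $B$.  They are
flat resolutions over $R$, and
\[
  (F \otimes_R G)_{\fq}
  \cong (F \otimes_A C) \otimes_C (G \otimes_B C).
\]
Hence
\[
  \Tor_j^R(M,N)_{\fq} \cong \Tor_j^C(M \otimes_A C , N \otimes_B C).
\]
Denote this $C$-module by $T_j$.  It is a localization of
$\Tor_j^R(M_{\fa},N)$, so it vanishes for $j \gg 0$.

Assume that (i) fails, and choose a prime $\fp$ of $C$ which is minimal
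in $\bigcup_{j > 0} \Supp T_j$.  By Theorem B${}^{\prime}$ it is
associated to $T_0$.  Since $T_0$ is torsion-free, $\fp$ contracts to a
minimal prime $\fs$ of $R$.  The module $(M_{\fa})_{\fs}$ has finite
flat dimension over the artinian local ring $R_{\fs}$, so it is flat.
But $(T_j)_{\fp}$ is a localization of $\Tor_j^R((M_{\fa})_{\fs},N)$, so
it vanishes for each $j \geq 1$.  This contradicts the choice of $\fp$.

\medskip
\noindent
(ii).  Let $U$ be the $B$-submodule of $N$ consisting of the elements
killed by some non-zero-divisor of $R$.  There is an exact sequence
\begin{align*}
  \Tor_1^R(M,N/U)_{\fq}
  \rightarrow (M \otimes_R U)_{\fq}
  & \stackrel{\varphi}{\rightarrow} (M \otimes_R N)_{\fq} \\
  & \rightarrow (M \otimes_R N/U)_{\fq} \rightarrow 0.
\end{align*}
The map $\varphi$ is zero because its source is torsion and its target
is torsion-free.  Hence $(M \otimes_R N/U)_{\fq}$ is torsion-free, and
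part (i), applied to $M$ and $N/U$, shows that $\varphi$ is injective.
So $(M \otimes_R U)_{\fq} = 0$, and Lemma \ref{lem:support} gives
$U_{\fb} = 0$.  Therefore $N_{\fb} \cong (N/U)_{\fb}$ is torsion-free.
\end{proof}

{
\noindent
{\it Proof } (of Theorem A${}^{\prime}$).
By the last part of Remark \ref{rmk:admissible}, we may localize at
$\fr$.  So assume that $R$ is local with maximal ideal $\fr$, residue
field $k$, and dimension $d$.  Each $A_i$ is a quotient of a
localization of a polynomial ring over $R$, and we may replace $A_i$ by
that localization.

Let $F_i$ be a free resolution of $M_i$ over $A_i$, and set
\[
  Z = F_1 \otimes_R \cdots \otimes_R F_n, \;\;\;\;\;
  T = M_1 \otimes_R \cdots \otimes_R M_n.
\]
Then $Z$ is a complex of flat $R$-modules which represents
$M_1 \LTensor_R \cdots \LTensor_R M_n$.  Each $(M_i)_{\fq_i}$ is
non-zero by Lemma \ref{lem:support}.

The statement about amplitude says that $Z_{\fq} \rightarrow T_{\fq}$ is
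a quasi-iso\-mor\-phism.  We prove this by induction on $n$, the case
$n = 1$ being clear.  For $n \geq 2$, set
$N = M_2 \otimes_R \cdots \otimes_R M_n$, and let $\fb$ be the
contraction of $\fq$ to $A_2 \otimes_R \cdots \otimes_R A_n$.  The
module $N_{\fb}$ is non-zero by Lemma \ref{lem:support} and torsion-free
by Proposition \ref{pro:two}(ii).  By induction,
\[
  (F_2 \otimes_R \cdots \otimes_R F_n)_{\fb} \rightarrow N_{\fb}
\]
is a quasi-isomorphism.  Tensoring with $F_1$ and localizing at $\fq$
gives $\HH_j(Z_{\fq}) \cong \Tor_j^R(M_1,N)_{\fq}$, which is zero for
$j \geq 1$ by Proposition \ref{pro:two}(i).

So $Z_{\fq}$ is a flat resolution of $T_{\fq}$ over $R$.  The K\"unneth
formula over $k$ gives
\[
  \Tor_j^R(k,T_{\fq})
  \cong \bigoplus_{j_1 + \cdots + j_n = j}
  \bigl( \Tor_{j_1}^R(k,M_1) \otimes_k \cdots \otimes_k
         \Tor_{j_n}^R(k,M_n) \bigr)_{\fq}.
\]
By Lemma \ref{lem:support}, a summand is non-zero precisely when
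$\Tor_{j_i}^R(k,(M_i)_{\fq_i}) \not= 0$ for each $i$.  Remark
\ref{rmk:quoted}(d) therefore shows
\[
  \fd_R T_{\fq}
  = \sup \bigl( k \LTensor_R T_{\fq} \bigr)
  = \sum_{i=1}^n \fd_R (M_i)_{\fq_i} < \infty.
\]
Since $R$ is Cohen-Macaulay, the depth formula over $R$ with
$P = T_{\fq}$ and $X = R$ now gives
\[
  \sum_{i=1}^n \fd_R (M_i)_{\fq_i} = d - \depth_R T_{\fq}.
\]
The depth is non-negative.  If $d \geq 1$, then $\fr$ contains a
non-zero-divisor of $R$.  It acts injectively on $T_{\fq}$, so
$\depth_R T_{\fq} \geq 1$.  This proves the inequality.
\hfill $\Box$
\medskip
}

{
\noindent
{\it Proof } (of Theorem A).
Let $\fp$ be a prime of $A$ with $M_{\fp} \not= 0$, and let $\fr$ be its
contraction to $R$.  The ring $R$ is admissible by Remark
\ref{rmk:admissible}, and $\fd_R M_{\fp}$ is finite because $R_{\fr}$ is
regular.

Let $\fq$ be the inverse image of $\fp$ under the multiplication map
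$A^{\otimes n} \rightarrow A$.  All $n$ contractions of $\fq$ to $A$ are
equal to $\fp$.  So $(M^{\otimes n})_{\fq}$ is non-zero by Lemma
\ref{lem:support}, and it is torsion-free by assumption.  Theorem
A${}^{\prime}$ gives
\[
  n \cdot \fd_R M_{\fp}
  \leq \max \{\, 0 \,,\, \dim R_{\fr} - 1 \,\} < n.
\]
Hence $M_{\fp}$ is flat over $R$ for each prime $\fp$ of $A$, and so $M$
is flat over $R$.
\hfill $\Box$
\medskip
}

\begin{thebibliography}{99}

\bibitem{ABM}
J.~Adamus, E.~Bierstone, and P.~D.~Milman, {\it Geometric Auslander
criterion for flatness}, Amer. J. Math. {\bf 135} (2013), 125--142.

\bibitem{Auslander}
M.~Auslander, {\it Modules over unramified regular local rings},
Illinois J. Math. {\bf 5} (1961), 631--647.

\bibitem{AI}
L.~L.~Avramov and S.~B.~Iyengar, {\it Detecting flatness over smooth
bases}, J. Algebraic Geom. {\bf 22} (2013), 35--47.

\bibitem{CFH}
L.~W.~Christensen, L.~Ferraro, and H.~Holm, {\it Amplitude inequalities
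for local (co)homology}, preprint (2026), arXiv:2606.02850.

\bibitem{FI}
H.-B.~Foxby and S.~Iyengar, {\it Depth and amplitude for unbounded
complexes}, Contemp. Math. {\bf 331} (2003), 119--137.

\bibitem{Fulton}
W.~Fulton, ``Intersection theory'', second edition, Springer, Berlin,
1998.

\bibitem{GK}
A.~Galligo and M.~Kwieci\'nski, {\it Flatness and fibred powers over
smooth varieties}, J. Algebra {\bf 232} (2000), 48--63.

\bibitem{Hartshorne}
R.~Hartshorne, ``Residues and duality'', Lecture Notes in Math., Vol.\
20, Springer, Berlin, 1966.

\bibitem{Hochster}
M.~Hochster, {\it Euler characteristics over unramified regular local
rings}, Illinois J. Math. {\bf 28} (1984), 281--285.

\bibitem{HW}
C.~Huneke and R.~Wiegand, {\it Tensor products of modules, rigidity and
local cohomology}, Math. Scand. {\bf 81} (1997), 161--183.

\bibitem{Iversen}
B.~Iversen, {\it Amplitude inequalities for complexes}, Ann. Sci.
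\'Ecole Norm. Sup. (4) {\bf 10} (1977), 547--558.

\bibitem{Jorgensen}
P.~J\o rgensen, {\it Amplitude inequalities for Differential Graded
modules}, Forum Math. {\bf 22} (2010), 941--948.  Numbering refers to
the arXiv version of January 2006.

\bibitem{Lichtenbaum}
S.~Lichtenbaum, {\it On the vanishing of Tor in regular local rings},
Illinois J. Math. {\bf 10} (1966), 220--226.

\bibitem{Matsumura}
H.~Matsumura, ``Commutative ring theory'', Cambridge Stud. Adv. Math.,
Vol.\ 8, Cambridge University Press, Cambridge, 1986.

\bibitem{Serre}
J.-P.~Serre, ``Alg\`ebre locale. Multiplicit\'es'', Lecture Notes in
Math., Vol.\ 11, Springer, Berlin, 1965.

\bibitem{Vasconcelos}
W.~V.~Vasconcelos, {\it Flatness testing and torsionfree morphisms},
J. Pure Appl. Algebra {\bf 122} (1997), 313--321.

\end{thebibliography}

\end{document}
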